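\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cM}{\mathcal M}
\newcommand{\cC}{\mathcal C}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cW}{\mathcal W}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\bw}{\mathbf w}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\gcl}{\gamma_{\rm cl}}
\newcommand{\lmin}{\lambda_{\min}}
\newcommand{\lmax}{\lambda_{\max}}
\newcommand{\row}{{\rm row}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Quantum decay and classical escape]{Quantum decay rates and the classical escape rate in planar chaotic scattering}
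\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Statement of Results}

This article bounds the quantum decay rates of a two-dimensional chaotic scatterer from below by an explicit fraction of its classical escape rate. The fraction is one half when all trapped trajectories are equally unstable. The trapped set need not be thin, and the system is fixed rather than random. We need one nonlinearity assumption, which we verify for the three-disc system.

We work in two settings.
\begin{itemize}
\item[(A)] $P(h)=-h^2\Delta_g+V$ on a surface which is Euclidean outside a compact set, with $V\in C_c^\infty$. The energy $E>0$ is regular, the flow is hyperbolic on the trapped set $K_E$, and $K_E$ has topological dimension one. Resonances are the poles $z$ of the continuation of $(P(h)-z)^{-1}$.
\item[(B)] The Dirichlet Laplacian outside finitely many disjoint smooth strictly convex obstacles in $\RR^2$, none of which meets the convex hull of two others (the \emph{no-eclipse condition}). The flow is the unit speed billiard flow. Resonances are the poles $k$ of the continuation of $(-\Delta-k^2)^{-1}$.
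\end{itemize}
For an invariant probability measure $\nu$ on the trapped set, let $H(\nu)$ be its entropy and $\lambda(\nu)$ its positive Lyapunov exponent. Let $\lmin,\lmax$ be the extreme values of $\lambda(\nu)$. The topological pressure and the \emph{classical escape rate} are
\[
\cP(s)=\max_\nu\big(H(\nu)-s\lambda(\nu)\big),\qquad \gcl=-\cP(1).
\]
We have $\gcl>0$ by \cite{BR}. The trapped set has dimension $2d_H+1$, where $\cP(d_H)=0$.

Ikawa \cite{Ik} and Gaspard--Rice \cite{GR} found a resonance-free strip of width $-\cP(1/2)$ for obstacles. Nonnenmacher and Zworski \cite{NZ} proved it for general hyperbolic trapping, and expected that it is not optimal. It gives nothing when $d_H\ge1/2$. Dolgopyat's method widens it by an unspecified amount \cite{Na,PS}. The fractal uncertainty principle gives some small gap for every $d_H<1$: see Bourgain--Dyatlov \cite{BD2} for hyperbolic surfaces and Vacossin \cite{Va} for (A) and (B). To our knowledge, explicit improvements have been available only in constant curvature. There Cohen and Dyatlov \cite{CD}, building on \cite{DZ}, obtain the gap $1/40$ at $d_H=1/2$.

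The expected answer is much larger. In numerical studies of the three-disc system, the decay rates cluster near $\gcl/2$ \cite{LSZ}. Jakobson and Naud \cite{JN} conjectured that $\gcl/2$ is the true gap of a hyperbolic surface.

\begin{quote}
{\bf Question:} For a given chaotic scatterer, how close to $\gcl/2$ is the gap?
\end{quote}

Our answer is in terms of the number
\begin{equation}\label{gstar}
\gamma_*=\min_\nu\ \frac{\lmin}{\lmin+\lambda(\nu)}\,\big(\lambda(\nu)-H(\nu)\big),
\end{equation}
which is the root of $\gamma+\cP(1-\gamma/\lmin)=0$. From \eqref{gstar}, $H(\nu)\le d_H\lambda(\nu)$ and $\cP(1/2)\ge-\lmin/2$ we get
\begin{equation}\label{sandwich}
\max\Big(\frac{\lmin}{\lmin+\lmax}\,\gcl,\ \ \frac{1-d_H}{2}\,\lmin,\ \ -\cP(1/2)\Big)\le\gamma_*\le\frac{\gcl}2 .
\end{equation}

\begin{thm}\label{t1}
In setting {\rm(B)}, suppose that the obstacles are discs of radius $a$ whose centres are at least $6a$ apart. For every $\gamma<\gamma_*$, only finitely many resonances satisfy $\Re k\ge1$, $\Im k\ge-\gamma$.
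\end{thm}

This covers the standard example of three unit discs centred on an equilateral triangle of side $6$. For it, numerical cycle expansions \cite{CB} give $\gcl\approx0.410$, and the short closed orbits have exponents between $0.573$ and $0.580$. These values are not rigorous and are not used below. They indicate
\[
-\cP(1/2)\approx0.12,\qquad \gamma_*\approx0.204,\qquad \gcl/2\approx0.205 .
\]

To state the general result, let $F$ be the Poincar\'e map (in (B), the billiard map). Let $\cT$ be its trapped set, $\tau$ the return time and $J^u$ the unstable Jacobian. A \emph{rectangle} $Q$ consists of distinct points $\rho_1,\dots,\rho_4\in\cT$ such that the pairs $\rho_1,\rho_2$ and $\rho_3,\rho_4$ lie on local unstable manifolds, and the pairs $\rho_2,\rho_3$ and $\rho_4,\rho_1$ lie on local stable manifolds. Put
\[
|Q|=d(\rho_1,\rho_2)\,d(\rho_1,\rho_4),\qquad
\Delta(Q)=\sum_{n\in\ZZ}\sum_{j=1}^4(-1)^j\log J^u(F^n\rho_j).
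\]
The series converges, and it is unchanged if a H\"older coboundary is added to $\log J^u$. Our nonlinearity assumption is that for some $\zeta\in\{0,1\}$,
\begin{equation}\tag{N}\label{N}
|\Delta(Q)|\asymp|Q|\,\big(\log(1/|Q|)\big)^\zeta\quad\text{for all small rectangles $Q$.}
\end{equation}
This is a dynamical analogue of the nonlinear phase condition of \cite{CD}. The logarithm comes from the Anosov cocycle \cite{HK}. The nonlinearity of the unstable Jacobian was used for Fourier decay in \cite{BD1,Le}.

\begin{thm}\label{t2}
Assume \eqref{N} and let $0<\gamma<\gamma_*$.

In setting {\rm(A)}, for every $C>0$ and all sufficiently small $h$, the operator $P(h)$ has no resonances in $[E-Ch,E+Ch]-i[0,\gamma h]$.

In setting {\rm(B)}, only finitely many resonances satisfy $\Re k\ge1$, $\Im k\ge-\gamma$.
\end{thm}

The Appendix proves \eqref{N} with $\zeta=1$ for the discs of Theorem \ref{t1}, which therefore follows from Theorem \ref{t2}. If $V=0$ and the curvature is a negative constant near the trapped geodesics, then $\log J^u$ is cohomologous to a multiple of $\tau$. In that case $\Delta(Q)$ is proportional to the symplectic area of $Q$, so \eqref{N} holds with $\zeta=0$, and $\gamma_*=\gcl/2$.

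We do not reach $\gcl/2$ in general: $\gamma_*$ is a little smaller when the Lyapunov exponents vary. Nor do we prove that there are resonances near the edge of the strip. Our key estimate needs some nonlinearity, since its analogue fails for linear Cantor sets \cite[Proposition 3.17]{DJ}.

\medskip
\noindent{\bf Notation.} We write $f\lesssim g$ for $f\le Cg$, and $f\asymp g$ if also $g\lesssim f$. We put $e(t)=e^{2\pi it}$. For a matrix $A$, $\|A\|$ is the operator norm on $\ell^2$ and $\|A\|_\row$ is the largest $\ell^2$ norm of a row. Entropies of random variables are in base $2$.

\section{Outline of the proof}

A resonance gives an almost invariant vector of an open quantum map. We expand the powers of this map over words $w$, and stop when the unstable Jacobian $J(w)$ reaches $1/h$. The operator attached to such a word is essentially of rank one. Estimating the words separately, as in \cite{NZ}, leads to $\cP(1/2)$. We keep their phases instead, and are led to the matrix
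\[
h^{1/2}\Big(\omega(w)^{1/2}\,e^{i\Phi(w,w')/h}\,\omega(w')^{1/2}\Big)_{w,w'} .
\]
Here $\Phi$ is an action, and $\omega(w)$ is $e^{\gamma t}$ with $t$ the duration of $w$. The key estimate, Proposition \ref{key}, bounds the norm of this matrix by the size of its rows and columns, up to a factor $h^{-\eps}$. This is what independent random phases would give. The rows and columns are small when $\gamma<\gamma_*$.

In \S\ref{s6} we reduce the estimate to weighted submatrices of the discrete Fourier transform. The reduction uses the factorization behind the fast Fourier transform, as in \cite{DJ}. We then suppose that the worst of these matrices has a larger norm than predicted, and derive a contradiction from two facts.

First, for each row and for most dilations of the phase, the part of the row which contributes to the large singular values is smaller than the factorization suggests (\S\ref{s72}). Second, a large norm forces the contributing trajectories to branch at most scales. By \eqref{N}, the dilations met along such trajectories cannot all be exceptional (\S\ref{s8}).

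Together these lower the size of the relevant rows by a fixed power. The argument can be repeated until the excess disappears. Playing an extremal exponent against an inverse theorem for convolutions follows Hochman \cite{Ho} and Shmerkin \cite{Sh}.

\section{Preliminaries}

We use the reduction to open quantum maps due to Nonnenmacher, Sj\"ostrand and Zworski. See \cite{NSZ1} for (A), \cite[Theorem 5]{NSZ2} for (B), and the summary in \cite[\S2]{Va}. In both settings $F$ is a symplectic map of a surface, and $\cT$ is a totally disconnected, locally maximal hyperbolic set.

\begin{prop}\label{nsz}
Fix $C,N_0>0$. In {\rm(A)}, let $z$ be a resonance with $|z-E|\le Ch$ and put $\Gamma=-\Im z/h$. In {\rm(B)}, let $k$ be a resonance with $\Gamma=-\Im k\le C$ and put $h=1/\Re k$. For small $h$ there are a compactly microlocalized Fourier integral operator $\cM$ associated with $F$, uniformly bounded on $L^2$, and a vector $u$ such that
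\[
\|u\|=1,\qquad \|\cM u-u\|\le h^{N_0}.
\]
The derivatives of the symbol of $\cM$ are $O(h^{-\eps})$ for every $\eps>0$. Near $\cT$ the principal symbol has modulus $e^{\Gamma\tau}+o(1)$.
\end{prop}

The cited theorems identify resonances with the zeros of a determinant $\det(I-\cM')$, where $\cM'$ agrees with $\cM$ up to an arbitrarily high power of $h$. We take $u$ to be a null vector of $I-\cM'$. A smooth coboundary in the symbol can be removed by an elliptic conjugation.

We also use the following part of Shmerkin's inverse theorem \cite[Theorem 2.1]{Sh}, with $q=2$.

\begin{prop}\label{shm}
Given $\eps_1>0$ and $D_0$, there are an integer $D\ge D_0$ and $\eps_2>0$ with the following property. Let $m$ be a large multiple of $D$. Let $f,\nu$ be probability measures on $\ZZ\cap[0,2^m)$ with $\|f*\nu\|_2\ge2^{-\eps_2m}\|f\|_2$. After translating $f$ and $\nu$, there are nonempty sets $A\subset\operatorname{supp}f$ and $B$, with $\nu(B)\ge2^{-\eps_1m}$, and numbers $R_l',R_l''$ such that:
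\begin{itemize}
\item each dyadic interval of length $2^{m-lD}$ which meets $A$ contains exactly $R'_l$ dyadic intervals of length $2^{m-(l+1)D}$ which meet $A$, and likewise for $B$ and $R''_l$;
\item for each $0\le l<m/D$, either $R''_l=1$ or $R'_l\ge2^{(1-\eps_1)D}$.
\end{itemize}
\end{prop}

\section{Classical Dynamics}

\subsection{Coding and generating functions}

The map $F|_\cT$ is conjugate to the shift on the two-sided paths of a finite directed graph \cite{Wa}. Passing to higher blocks, we can make the disjoint compact sets $\cT_v$ and $\cT_a$, attached to vertices and edges, as small as we like. Finite paths $w$ are \emph{words}, left-infinite paths $y$ are \emph{pasts}, and right-infinite paths $x$ are \emph{futures}. A past and a future which meet at a vertex determine a point $(y|x)\in\cT$.

Near each $\cT_v$ take affine symplectic coordinates $(q,\xi)$ whose axes are the unstable and stable directions at one point. We normalize them by an adapted metric. Near $\cT_a$ the map $F:(q,\xi)\mapsto(q',\xi')$ is then given by
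\[
q=\partial_\xi S_a(q',\xi),\qquad \xi'=\partial_{q'}S_a(q',\xi).
\]
Given $\eps_0>0$, for a fine enough coding we can extend $S_a$ to $\RR^2$ so that its derivatives of order at least two are bounded, and its Hessian is within $\eps_0$ of that of $q'\xi/\Lambda_a$. Here $|\Lambda_a|\ge\Lambda_0>1$, with $\Lambda_0$ independent of the coding.

Let $S_w(q',\xi)$ generate the composition of the extended maps along $w$. Put
\[
b_w=\partial_{q'}\partial_\xi S_w,\qquad J(w)=|b_w(0,0)|^{-1},\qquad J(\emptyset)=1 .
\]
For futures starting at the same vertex, let $d(x,x')=1/J(w)$, where $w$ is their longest common prefix. Define $d(y,y')$ in the same way with suffixes.

The next lemma collects the usual bounded distortion estimates; compare \cite{PY} and \cite[\S5.1]{NZ}. All bounds hold on compact sets, uniformly in words, pasts and futures.

\begin{lem}\label{dist}
{\rm(i)} The functions $S_w-S_w(0,0)$ and $\log(J(w)|b_w|)$ are bounded in $C^\infty$, and $|\partial_{q'}^2S_w|,|\partial_\xi^2S_w|\le1/2$. The number $J(w)$ is comparable to the unstable Jacobian along $w$. In particular $J(ww')\asymp J(w)J(w')$.

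{\rm(ii)} The unstable and stable leaves through $(y|x)$ are graphs $\xi=\varphi_y'(q)$ and $q=\psi_x'(\xi)$, with $\varphi_y(0)=\psi_x(0)=0$. If $y$ ends with $w$ and $x$ starts with $w$, then
\[
S_w(q',\xi)-S_w(0,0)-\varphi_y(q')-\psi_x(\xi)=O_{C^\infty}(1/J(w)).
\]
Hence $\varphi_y-\varphi_{y'}=O_{C^\infty}(d(y,y'))$ and $\psi_x-\psi_{x'}=O_{C^\infty}(d(x,x'))$.

{\rm(iii)} Each unstable leaf has a coordinate $\iota_y$, uniformly smooth in $q$ with $\iota_y'\asymp1$ and H\"older in $y$ in the $C^1$ norm, in which $F$ is affine. Write $\iota_y(x)$ for its value at $(y|x)$. There is $\vartheta\in(0,1)$ such that
\begin{gather*}
\iota_y(wx)=\Lambda(y,w)^{-1}\iota_{yw}(x)+{\rm const},\qquad|\Lambda(y,w)|\asymp J(w),\\
|\iota_y(x)-\iota_y(x')|\asymp d(x,x'),\\
|\iota_y(x)-\iota_{y'}(x)|+\Big|\frac{\Lambda(y,w)}{\Lambda(y',w)}-1\Big|+\Big|\frac{\iota_y(x)-\iota_y(x')}{\iota_{y'}(x)-\iota_{y'}(x')}-1\Big|\lesssim d(y,y')^\vartheta .
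\end{gather*}
The function $\log|\Lambda(y,x_0)|$, where $x_0$ is the first edge of $x$, is H\"older cohomologous to $\log J^u$. Stable leaves have coordinates $\iota^*_x$ with the symmetric properties.
\end{lem}

\begin{proof}
An orbit along $w$ with prescribed $\xi$ and $q'$ solves
\[
q_{l-1}=\partial_\xi S_{a_l}(q_l,\xi_{l-1}),\qquad \xi_l=\partial_{q'}S_{a_l}(q_l,\xi_{l-1}).
\]
For small $\eps_0$ this is a contraction in $\ell^\infty$, also with small exponential weights. So the derivatives of the solution in $(q',\xi)$ decay exponentially away from the ends of $w$. Summing along the orbit gives (i), and integrating $b_w$ gives (ii).

For (iii), let $q_{-n}(q)$ be the $n$th preimage along the leaf and put
\[
\iota_y(q)=\lim_{n\to\infty}\big(q_{-n}(q)-q_{-n}(0)\big)/q_{-n}'(0).
\]
The convergence is exponential, which gives the H\"older dependence on $y$. The estimates involving $x,x'$ follow by removing their common prefix, since different sets $\cT_a$ are a positive distance apart.
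\end{proof}

By (iii) there are $O(M)$ words with $J(w)\le M$, up to a bounded factor in each dyadic range. Since $\cP(1)<0$ we also have
\begin{equation}\label{summ}
\sum_wJ(w)^{-1}<\infty .
\end{equation}

\subsection{The action and the nonlinearity}

For a function $G$ of a future and a past, write
\[
\square G=G(x,y)-G(x',y)-G(x,y')+G(x',y').
\]
Let $\Phi(x,y)$ be the critical value in $(q,\xi)$ of $\varphi_y(q)-q\xi+\psi_x(\xi)$. The critical point is $(y|x)$, and it is nondegenerate.

\begin{lem}\label{phase}
We have $|\square\Phi|\lesssim d(x,x')d(y,y')$. Suppose that $x,x'$ are within $r$ of $x_0$ and $y,y'$ are within $r$ of $y_0$. Then, for some $c=c(x_0,y_0)$ with $|c|\asymp1$,
\[
\square\Phi=c\,\big(\iota_{y_0}(x)-\iota_{y_0}(x')\big)\big(\iota^*_{x_0}(y)-\iota^*_{x_0}(y')\big)+O\big(r^\vartheta d(x,x')d(y,y')\big).
\]
\end{lem}

\begin{proof}
Interpolate linearly from $\varphi_y$ to $\varphi_{y'}$ and from $\psi_x$ to $\psi_{x'}$, with parameters $t_1,t_2$. Call the two differences $\dot\varphi,\dot\psi$, and put $\mathcal D=1-\varphi''\psi''$. At the critical point,
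\[
\partial_{t_2}q=\dot\psi'/\mathcal D,\qquad \partial_{t_1}\xi=\dot\varphi'/\mathcal D,\qquad \partial_{t_1}\partial_{t_2}\Phi=\dot\varphi'\dot\psi'/\mathcal D .
\]
Integrating over $[0,1]^2$ and using Lemma \ref{dist}(ii) gives the first claim.

In the second case all the critical points lie within $O(r)$ of $(y_0|x_0)$. So $\dot\varphi'$, $\dot\psi'$ and $\mathcal D$ are constant up to errors $O(r\,d(y,y'))$, $O(r\,d(x,x'))$ and $O(r)$. Hence $\square\Phi$ is $\mathcal D$ times the product of the increments of $q$ and $\xi$, up to $O(r\,d(x,x')d(y,y'))$. Lemma \ref{dist}(iii) converts these increments into those of $\iota_{y_0}$ and $\iota^*_{x_0}$.
\end{proof}

Put $\sigma(y,w)=\log_2|\Lambda(y,w)|$, so that $\sigma(y,ww')=\sigma(y,w)+\sigma(yw,w')$. Fix a past $y_v$ ending at each vertex $v$. For $y$ ending at $v$, let $\Theta(x,y)$ be the limit of $\sigma(y,w)-\sigma(y_v,w)$ as $w$ runs through the prefixes of $x$. By Lemma \ref{dist}(iii), $\Theta$ is $\vartheta$-H\"older in each variable, and
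\begin{equation}\label{Theta}
\sigma(y,w)=\sigma(y_v,w)+\Theta(x,y)+O(J(w)^{-\vartheta})\quad\text{if $x$ starts with $w$.}
\end{equation}
Computing $\Delta(Q)$ with $\log|\Lambda(y,x_0)|$ in place of $\log J^u$ shows that $|\Delta(Q)|=|\square\Theta|\log2$. The flow along $F$ preserves $\Delta(Q)$, and it preserves $|Q|$ up to a bounded factor. So \eqref{N} says that
\begin{equation}\label{NT}
|\square\Theta|\asymp t\,\big(\log(1/t)\big)^\zeta\quad\text{whenever }t=d(x,x')d(y,y')\text{ is small.}
\end{equation}

\section{Quantum Dynamics}

\subsection{The key estimate}

Give each edge a weight $\omega_a>0$, and let $\omega(w)$ be the product of the weights along $w$. Suppose that $\mu,s\ge0$ satisfy
\begin{equation}\label{wts}
\sup_w\omega(w)J(w)^{-\mu}<\infty,\qquad\sum_w\omega(w)J(w)^{-s}<\infty,
\end{equation}
and put $\beta_0=(\mu+s)/2$.

Let $m',m$ be words which meet at a vertex, and let $L\asymp(hJ(m')J(m))^{-1}$. A \emph{block of size $L$} over $(m',m)$ is a matrix
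\[
\Big(\omega(w)^{1/2}\,e^{i\Phi(x_w,y_{w'})/h}\,\omega(w')^{1/2}\Big)_{w,w'} .
\]
Here $w$ and $w'$ range over sets of words with $J(w)\asymp J(w')\asymp L$. The future $x_w$ starts with $mw$, and the past $y_{w'}$ ends with $w'm'$. By \eqref{wts}, the rows and columns of a block have norm $O(L^{\beta_0})$.

\begin{prop}\label{key}
Assume \eqref{N} and \eqref{wts}. For every $\eps>0$, the blocks over $(\emptyset,\emptyset)$ have norm $O(h^{-\beta_0-\eps})$.
\end{prop}

This is proved in \S\S\ref{s6}--\ref{s8}. We first deduce Theorem \ref{t2} from it.

\subsection{Proof of Theorem \ref{t2}}

Since $\gamma<\gamma_*$, we can choose $\mu>\gamma/\lmin$ and $s\in(0,1-\mu)$ with $\cP(s)<-\gamma$. Thus $\beta_0<1/2$. Put
\[
\omega_a=(1+C\eps_0)\max_{\cT_a}e^{\gamma\tau}.
\]
The variational principle gives \eqref{wts} if $\eps_0$ is small and the coding is fine.

Suppose that the theorem fails. Then we have $\cM$ and $u$ as in Proposition \ref{nsz}, with $\Gamma\le\gamma$, along a sequence $h\to0$. The number $N_0$ will be chosen last.

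\smallskip
\noindent\emph{Step 1: localization.} Let $\chi=\sum_a\chi_a$, where $\chi_a$ is a microlocal cutoff to a small neighbourhood of $\cT_a$, equal to $1$ near $\cT_a$. Put $\cM_a=\cM\chi_a$ and $\cM_0=\cM\chi$.

By compactness, the midpoint of a long enough orbit segment in the microsupport of $\cM$ lies where $\chi=1$. So for some $n_0$, any product with $n_0$ factors $\cM$ or $\cM_0$ on each side of $1-\chi$ is $O(h^\infty)$. Put $u_0=\cM_0^{n_0}u$. Using $u=\cM^{n_0}u+O(h^{N_0})$ we obtain
\[
\cM_0u_0=u_0+O(h^{N_0}),\qquad \cM^{n_0}u_0=u+O(h^{N_0}).
\]
In particular $\|u_0\|\gtrsim1$.

For $w=a_1\dots a_n$ put $\cM_w=\cM_{a_n}\cdots\cM_{a_1}$. Products along sequences which are not paths are $O(h^\infty)$. Let $\cW$ be the set of words with $J(w)\ge1/h$ all of whose proper suffixes have $J<1/h$. These words have length $O(\log(1/h))$. Substituting the equation for $u_0$ into itself until each word belongs to $\cW$ gives
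\begin{equation}\label{stop}
u_0=\cM_\cW u_0+O(h^{N_0-C}),\qquad \cM_\cW=\sum_{w\in\cW}\cM_w ,
\end{equation}
with $C$ independent of $N_0$.

\smallskip
\noindent\emph{Step 2: expansion in operators of rank one.} We quantize the affine charts by metaplectic operators. Let $\mathcal F_h$ be the unitary semiclassical Fourier transform. Modulo $O(h^\infty)$,
\[
\cM_wf(q')=(2\pi h)^{-1/2}\int e^{iS_w(q',\xi)/h}\alpha_w(q',\xi)\,\mathcal F_hf(\xi)\,d\xi .
\]
The amplitude $\alpha_w$ is supported in a fixed compact set. For $w\in\cW$, each of its derivatives is $O(h^{-\eps}\omega(w)J(w)^{-1/2})$.

This is the iterated stationary phase estimate of \cite[Proposition 4.1]{NZ}, applied to the plane waves $e^{iq\xi/h}$. In that proof the principal symbols multiply, and each derivative costs a power of the length of $w$. Here it may also cost $h^{-\eps}$. Derivatives in $\xi$ are handled by the same induction, because the maps $(q',\xi)\mapsto(q_l,\xi)$ have uniformly bounded derivatives.

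For $w\in\cW$ choose a past $y_w$ ending with $w$ and a future $x_w$ starting with $w$. Since $J(w)\asymp1/h$, Lemma \ref{dist}(ii) lets us replace $S_w$ by $\varphi_{y_w}(q')+\psi_{x_w}(\xi)$ without changing the bounds on the amplitude. Expanding the amplitude in a Fourier series gives
\begin{gather*}
\cM_wf=\sum_{l,l'\in\ZZ}c_{w,l,l'}\,g_{w,l'}(f)\,f_{w,l},\qquad |c_{w,l,l'}|\le C_{n,\eps}\,h^{-\eps}\omega(w)(1+|l|+|l'|)^{-n},\\
f_{w,l}=e_l\,e^{i\varphi_{y_w}/h},\qquad g_{w,l'}(f)=\int e_{l'}\,e^{i\psi_{x_w}/h}\,\mathcal F_hf\,d\xi ,
\end{gather*}
for every $n$. Here $e_l$ is the $l$th Fourier mode multiplied by a fixed cutoff.

\smallskip
\noindent\emph{Step 3: the matrix of overlaps.} If $w$ can follow $w'$, stationary phase gives
\[
g_{w,l'}(f_{w',l})=h^{1/2}e^{i\Phi(x_w,y_{w'})/h}\,G_{l',l}(x_w,y_{w'}).
\]
The function $G_{l',l}(x,y)$ is bounded and Lipschitz in $x$ with respect to $d$, with constants polynomial in $l,l'$. To see the Lipschitz bound, interpolate linearly between $\psi_x$ and $\psi_{x'}$, and use stationary phase with a parameter.

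Telescoping along the prefixes of $x$, we can write
\[
G_{l',l}(x,y)=\sum_{m}\one[x\text{ starts with }m]\,c_m(y),\qquad |c_m(y)|\lesssim1/J(m).
\]
By \eqref{summ}, entrywise multiplication by $G_{l',l}$ increases the norm of a matrix by at most a polynomial in $l,l'$.

Now expand $\cM_\cW^n$, and split each factor $\omega(w)$ equally between the two adjacent overlaps. Proposition \ref{key} gives
\[
\|\cM_\cW^n\|\le C_n\,h^{-C}\big(h^{1/2-\beta_0-2\eps}\big)^{n-1},
\]
with $C$ independent of $n$. As $\beta_0<1/2$, the right-hand side tends to zero for small $\eps$ and some fixed $n$. For large $N_0$ this contradicts \eqref{stop}. \qed

\section{Reduction to Fourier matrices}\label{s6}

\subsection{Model matrices}

An \emph{unstable set} is a set $X=\{\lambda\iota_y(x)+c\}\subset\RR$. Here $y$ and $\lambda\ne0$, $c\in\RR$ are fixed, and $x$ runs over the futures which can follow $y$. We identify the points of $X$ with these futures.

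For $x\in X$ and $r>0$, let $w(x,r)$ be the shortest prefix $w$ of $x$ with $J(w)\ge|\lambda|/r$. Put $W(x,r)=\omega(w(x,r))^{1/2}$. If $|x-x'|\lesssim r\asymp r'$, then $w(x,r)$ and $w(x',r')$ differ by $O(1)$ final letters, so $W(x,r)\asymp W(x',r')$. For each dyadic interval $I$ which meets $X$, choose a point $x_I\in I\cap X$ and put $W(I)=W(x_I,|I|)$. \emph{Stable sets} $Y$ and their weights $W'$ are defined symmetrically.

A \emph{model matrix of size} $M=2^n$ is a matrix
\[
A(j,k)=\frac{W([j,j+1))}{W([0,M))}\;e(jk/M)\;\frac{W'([k,k+1))}{W'([0,M))} .
\]
The indices run over the integers in $[0,M)$ such that $[j,j+1)$ meets $X$ and $[k,k+1)$ meets $Y$. We allow all $X$, $Y$ and all choices of points. By \eqref{wts},
\begin{equation}\label{rows}
\text{every row and column of $A$ has norm }O(M^{\beta_0}).
\end{equation}

\begin{prop}\label{lin}
Assume \eqref{N}. For every $\eps>0$, model matrices of size $M$ have norm $O(M^{\beta_0+\eps})$.
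\end{prop}

Call two matrices \emph{equivalent} if they differ by unimodular row and column factors and by $O(1)$ entrywise factors $e(f_jg_k)$, with $f,g$ real and bounded. Equivalent matrices have the same row norms. Expanding the exponential in its Taylor series shows that they have comparable operator norms.

\begin{lem}\label{comp}
Let $x_j\in X$ and $y_k\in Y$ lie in intervals of length $O(M)$, with $O(1)$ of them in each unit interval. Suppose that
\[
u_j=x_j+O(1),\quad v_k=y_k+O(1),\quad |W_j|\lesssim\frac{W(x_j,1)}{W(x_j,M)},\quad |W_k'|\lesssim\frac{W'(y_k,1)}{W'(y_k,M)} .
\]
Then $(W_j\,e(u_jv_k/M)\,W'_k)$ splits into $O(1)$ submatrices. Up to bounded row and column factors, each is equivalent to a submatrix of a model matrix of size $M$.
\end{lem}

\begin{proof}
Split the points into $O(1)$ groups, each lying in one dyadic interval of length $M$ with at most one point in each $[j,j+1)$. Translate these intervals to $[0,M)$. Then replace $u_j,v_k$ by the integer parts of $x_j,y_k$.
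\end{proof}

\subsection{Proposition \ref{lin} implies Proposition \ref{key}}

Consider a block of size $L=L_1L_2$ over $(m',m)$, with $L_1,L_2$ large. Write its row words as $w_1w_2$, where $w_1$ is the shortest prefix with $J(w_1)\ge L_1$. Write its column words as $w_2'w_1'$, where $w_1'$ is the shortest suffix with $J(w_1')\ge L_2$. Then $J(mw_1)J(w_1'm')\asymp1/h$.

Choose a future $\bar x$ starting with $mw_1$ and a past $\bar y$ ending with $w_1'm'$, and define $\mathcal E$ by
\[
\Phi(x,y)=\Phi(x,\bar y)-\Phi(\bar x,\bar y)+\Phi(\bar x,y)+h\,\mathcal E(x,y).\]
Without $\mathcal E$, the block factors as $T_2\mathcal DT_1$ through the space indexed by the pairs $(w_1,w_1')$. Here $\mathcal D$ is a diagonal unitary, $T_1$ is a direct sum of blocks of size $L_1$ over $(w_1'm',m)$, and $T_2$ is a direct sum of blocks of size $L_2$ over $(m',mw_1)$.

The function $\mathcal E$ vanishes when $x=\bar x$ or $y=\bar y$, and $\square\mathcal E=\square\Phi/h$. Telescoping in both variables and using Lemma \ref{phase} gives
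\[
e^{i\mathcal E(x,y)}=\sum_{p,p'}c_{p,p'}(w_1,w_1')\,\one[x\text{ starts with }mw_1p]\,\one[y\text{ ends with }p'w_1'm'],
\]
with $|c_{p,p'}|\lesssim1/(J(p)J(p'))$. Each term restricts the rows and the columns, and multiplies $\mathcal D$ by a bounded diagonal matrix. By \eqref{summ}, the norm of the block is $O(\|T_1\|\|T_2\|)$.

Fix a large $K$, put $M=h^{-1/K}$, and apply this $K-1$ times. It remains to multiply the largest norms of blocks of size $M$ with $J(m)\asymp M^{i-1}$ and $J(m')\asymp M^{K-i}$, for $1\le i\le K$.

Let $K_0=\lceil(\mu+2)/\vartheta\rceil$, and suppose that $i-1$ and $K-i$ are at least $K_0$. By Lemma \ref{phase}, up to functions of the row or the column alone,
\[
\Phi/h=c\,\iota_{y_0}(x)\iota^*_{x_0}(y)/h+O(M^{1-\vartheta K_0}).
\]
The entries are $O(M^\mu)$ and there are $O(M)$ rows and columns, so the error contributes $O(1)$ to the norm. After rescaling $\iota_{y_0}$ and $\iota^*_{x_0}$, the main term has the form treated in Lemma \ref{comp}. So the block has norm $O(M^{\beta_0+\eps})$.

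For the other $2K_0$ values of $i$ we use the trivial bound $O(M^{\mu+1})$. The product is $O(h^{-\beta_0-\eps-2K_0(\mu+1)/K})$, and $K$ is arbitrary. \qed

\section{Proof of the bound for Fourier matrices}\label{s7}

Let $\beta$ be the infimum of the exponents $b$ such that model matrices of size $M$ have norm $O(M^b)$. We suppose that
\[
\eta=\beta-\beta_0>0,\qquad\text{and put}\quad\kappa=\eta/12 .
\]
A model matrix has at most $M$ rows, so $\eta\le1/2$ by \eqref{rows}.

Call a family of matrices of size $M$ \emph{negligible} if their norms are $O(M^{\beta-c})$ for some $c>0$. Say that a family is of \emph{class $\cC(\varrho)$} if each member is a sum $A'+\widetilde A$, with $A'$ negligible and $\|\widetilde A\|_\row=O(M^\varrho)$. This property is preserved by equivalence and by the operations of Lemma \ref{comp}.

\begin{prop}\label{boot}
There is $c_*>0$, independent of $\varrho$, such that if the model matrices are of class $\cC(\varrho)$, then they are of class $\cC(\varrho-c_*)$.
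\end{prop}

This implies Proposition \ref{lin}. Indeed, the model matrices are of class $\cC(\beta_0)$ by \eqref{rows}. After finitely many steps they are of class $\cC(\beta_0-1/2)$. Their norms are then $O(M^{\beta-c}+M^{\beta_0})$, contrary to the definition of $\beta$.

\subsection{Factorization and flat sets}

Let $M=M_1M_2$, and write $j=j_1M_2+j_2$ and $k=k_1M_1+k_2$, with $0\le j_2<M_2$ and $0\le k_2<M_1$. Then
\begin{equation}\label{fft}
\frac{jk}M=j_1k_1+\frac{j_1k_2}{M_1}+\frac{j_2k_1}{M_2}+\frac{j_2}{M_2}\cdot\frac{k_2}{M_1}.
\end{equation}
The weights factor exactly. So a model matrix $A$ is equivalent to $T_2T_1$. Here $T_1$ is a direct sum, over $k_1$, of model matrices of size $M_1$ in the variables $(j_1,k_2)$. Likewise $T_2$ is a direct sum, over $j_1$, of model matrices of size $M_2$ in the variables $(j_2,k_1)$. Restrictions on the rows or columns of $A$ pass to these factors.

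Take $M_1=M_2=\sqrt M$, and let $I$ be an interval of length $\sqrt M$. If the rows or the columns are restricted to $I$, one of the two factors has only $O(1)$ rows or columns in each summand. By \eqref{rows},
\begin{equation}\label{short}
\|\one_IA\|+\|A\one_I\|\le M^{\beta-\eta/2+o(1)} .
\end{equation}

We say that $U\subset[0,2^m)$ is \emph{flat} on an integer interval $[u,u+D]\subset[0,m]$ if each dyadic interval of length $2^{m-u}$ contains at most $D$ dyadic intervals of length $2^{m-u-D}$ which meet $U$. We call $U\subset[0,2^n)$ \emph{thin} if it is flat on nonoverlapping intervals of length $D$ whose total length is at least $\kappa n/8$.

\begin{lem}\label{thin}
There is $D_0$ such that for each fixed $D\ge D_0$, every thin set $U$ and every model matrix $A$ of size $M$ satisfy $\|\one_UA\|\lesssim M^{\beta-\eta\kappa/16}$.
\end{lem}

\begin{proof}
Apply \eqref{fft} at the endpoints of the flat intervals. This gives at most $2n/D+1$ factors. A factor of size $M'$ has norm at most $C_\eps M'^{\,\beta+\eps}$. A factor belonging to a flat interval has at most $D$ rows in each summand, so its norm is at most $C\sqrt D\,2^{D\beta_0}$. Hence
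\[
\|\one_UA\|\le(C_\eps\sqrt D)^{2n/D+1}M^{\beta+\eps-\eta\kappa/8}.
\]
Take $\eps=\eta\kappa/32$ and then $D_0$ large.
\end{proof}

\subsection{Averaging over dilations}\label{s72}

From now on we assume that the model matrices are of class $\cC(\varrho)$.

\begin{lem}\label{avg}
Let $A$ be a model matrix of size $N=L^2$, where $L$ is a power of $4$. For $\alpha\in N^{-1}\ZZ$ with $|\alpha|\asymp1$, let $A_\alpha$ be obtained by replacing $e(jk/N)$ with $e(\alpha jk/N)$. There are sets $\cB(j)$ with $\#\cB(j)\lesssim N^{1-\kappa}$ and the following property. The submatrices of $A_\alpha$ formed by the rows $j$ with $\alpha\notin\cB(j)$ are of class $\cC(\varrho-\kappa)$, uniformly in $A$ and $\alpha$.
\end{lem}

\begin{proof}
Write $\alpha=\alpha_0+t/L^2$, with $\alpha_0\in L^{-1}\ZZ$ and $t\in\{0,\dots,L-1\}$, and fix $\alpha_0$. Write $j=pL+p'$ and $k=qL+q'$. As in \eqref{fft}, $A_\alpha$ is equivalent to the matrix
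\[
B_t\big((p,p'),(q,q')\big)=A_2^p(p',q)\;e\big((\alpha_0+t/L^2)pq\big)\;A_1^q(p,q').
\]
Here $A_1^q$ and $A_2^p$ are model matrices of size $L$ with their phases multiplied by $\alpha_0$. They do not depend on $t$. By Lemma \ref{comp} they have norm at most $L^{\beta+o(1)}$, satisfy \eqref{short}, and are of class $\cC(\varrho)$.

Let $\widetilde A_1^q,\widetilde A_2^p$ be their parts with row norms $O(L^\varrho)$. Define $\widetilde B_t$ by the formula for $B_t$, with these in place of $A_1^q,A_2^p$. Then $B_t-\widetilde B_t$ is negligible.

Let $P_t$ project onto the right singular vectors of $B_t$ whose singular values exceed $L^{2\beta-\eta/8}$. In the decomposition
\[
B_t=B_t(1-P_t)+(B_t-\widetilde B_t)P_t+\widetilde B_tP_t
\]
the first two terms are negligible. If $\delta_j$ is the $j$th basis vector, the $j$th row of the last term has norm
\begin{equation}\label{rowP}
\|P_t\widetilde B_t^*\delta_j\|\le L^{-2\beta+\eta/8}\,\|B_t\widetilde B_t^*\delta_j\| .
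\end{equation}

Fix $j=(p,p')$. Let $\psi$ be the conjugate of row $p'$ of $\widetilde A_2^p$, and let $\phi_q$ be the conjugate of row $p$ of $\widetilde A_1^q$. Put
\[
f_m(q)=e\big(\alpha_0(m-p)q\big)\,\psi(q)\,(A_1^q\phi_q)(m).
\]
These vectors do not depend on $t$, and
\begin{equation}\label{fourth}
\|B_t\widetilde B_t^*\delta_j\|^2=\sum_m\big\|A_2^m\big[e\big(t(m-p)\,\cdot\,/L^2\big)f_m\big]\big\|^2 .
\end{equation}
Moreover, using \eqref{short} for the second bound,
\[
\sum_m\|f_m\|^2\le L^{2\beta+4\varrho+o(1)},\qquad\sum_{|m-p|<\sqrt L}\|f_m\|^2\le L^{2\beta+4\varrho-\eta+o(1)} .
\]
So the terms of \eqref{fourth} with $|m-p|<\sqrt L$ contribute at most $L^{4\beta+4\varrho-\eta+o(1)}$.

For $|m-p|\ge\sqrt L$ we average in $t$. Take a Schwartz function $\chi\ge0$ with $\chi\ge1$ on $[0,1]$ and $\operatorname{supp}\hat\chi\subset[-1,1]$. By Poisson summation, $\sum_{t\in\ZZ}\chi(t/L)e(t\theta)$ vanishes unless $\theta$ is within $1/L$ of an integer.

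Split the variable $q$ into intervals $I$ of length $\sqrt L$. Since $\sqrt L\le|m-p|<L$, each $I$ has nonzero averaged cross terms with only $O(1)$ others. Hence the average over $0\le t<L$ of the $m$th term of \eqref{fourth} is
\[
\lesssim\sum_I\|A_2^m\one_I\|^2\,\|\one_If_m\|^2\le L^{2\beta-\eta+o(1)}\|f_m\|^2 .
\]

Altogether, the average of \eqref{fourth} is at most $L^{4\beta+4\varrho-\eta+o(1)}$. By \eqref{rowP} and Chebyshev's inequality, the $j$th row of $\widetilde B_tP_t$ has norm at most $L^{2\varrho-\eta/6}=N^{\varrho-\kappa}$, except for a fraction $O(L^{-\eta/3})$ of the values of $t$. Let $\cB(j)$ consist of the corresponding $\alpha$, for all $\alpha_0$.
\end{proof}

\subsection{Proof of Proposition \ref{boot}}

Let $K$ be a large integer and $D\ge D_0$. Both will be fixed in Proposition \ref{spread}, independently of $\varrho$. By Lemma \ref{comp}, it suffices to consider a model matrix $A$ of size $N=M^K$, where $M=2^n$ with $n$ even.

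Let $X=\{\lambda\iota_y(x)+c\}$ be its unstable set. If $|\lambda|<NM^{-1/2}$, then $X$ meets $O(1)$ dyadic intervals of length $NM^{-1/2}$, and $A$ is negligible by \eqref{fft} and \eqref{rows}. So we assume that $|\lambda|\ge NM^{-1/2}$.

A row or column \emph{cell of level $i$} is a dyadic subinterval of $[0,N)$ of length $M^{K-i}$ which meets $X$ or $Y$, respectively. A \emph{state at time $i$} is a row cell of level $i$ together with a column cell of level $K-i$.

By \eqref{fft}, $A$ is equivalent to a product $T_K\cdots T_1$, where $T_i$ maps functions of the states at time $i-1$ to functions of the states at time $i$. The product $T_{i+r}\cdots T_{i+1}$ is a direct sum over the pairs $(I,I')$ of cells of levels $i$ and $K-i-r$. Each summand is equivalent to a model matrix of size $M^r$, whose rows and columns are subcells of $I$ and $I'$. Two states are joined by at most one path. So row norms are submultiplicative for matrices with these block structures.

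For $x\in X$ and $1\le i\le j\le K$ put
\[
w_i=w(x,M^{K-i}),\qquad w_j=w_iw_{i,j},\qquad \sigma_i=\sigma(y,w_i),
\]
and let $\bw_{i,j}=(w_{i,i+1},\dots,w_{j-1,j})$. We have $J(w_{i,j})\asymp M^{j-i}$ and $2^{\sigma_i}\asymp|\lambda|M^{i-K}$. A cell of level $i$ determines $w_i$ up to $O(1)$ possibilities, and conversely. Put $k_0=\lceil1/\vartheta\rceil$.

\smallskip
\noindent\emph{Step 1: good states.} Let $r\ge2$ be even, with $i>k_0r$ and $i+r\le K$. Consider the summand $(I,I')$ of $T_{i+r}\cdots T_{i+1}$. For $x\in X\cap I$ write $x=w_i\tilde x$ and $w^-=w_{i-k_0r,i}$. Let $y^-$ be a past ending with $w^-$, chosen as a function of $w^-$ alone. By Lemma \ref{dist}(iii),
\[
\iota_{yw_i}(\tilde x)=\iota_{y^-}(\tilde x)+O(M^{-r}).
\]

Fix $c_0>0$ so small that $|c_0\iota|<1/2$ always. Let $X^*$ be the unstable set $\{M^r(c_0\iota_{y^-}+1/2)\}$, and let $j^*(x)$ be the integer part of its point $\tilde x$. Let $\alpha(x)$ be $\lambda M^{i-K}/(c_0\Lambda(y,w_i))$, rounded to $M^{-r}\ZZ$. Then $|\alpha(x)|\asymp1$, and the row of the summand which contains $x$ has index
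\begin{equation}\label{jstar}
j=\alpha(x)\,j^*(x)+{\rm const}+O(1),
\end{equation}
where the constant depends only on $I$ and $w_i$. The weights of $j$ and of $j^*$ are both comparable to $\omega(w_{i,i+r})^{1/2}$.

Apply Lemma \ref{avg} to the model matrix whose rows come from $X^*$ and whose columns are those of the summand. The resulting sets $\cB(j^*)$ depend only on $j^*$, $w^-$ and $I'$. Call the row containing $x$, and the corresponding state at time $i+r$, \emph{good} if $\alpha(x)\notin\cB(j^*(x))$ for at least one point $x$ of that row cell.

Group the good rows according to the $O(1)$ values of $w_i$. Within a group, $\alpha$ and $w^-$ are fixed and $j\mapsto j^*$ is boundedly many to one. So \eqref{jstar} and Lemma \ref{avg} show that the good rows of the summand form a matrix of class $\cC(\varrho-\kappa)$. From now on a state is called good if it is good for some admissible $(i,r)$.

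\smallskip
\noindent\emph{Step 2: pruning.} We define sets $Z_i$ of states at time $i$, backwards in time. Let $Z_K$ consist of the states which are not good. Given $Z_i$, call a summand of $T_i$ \emph{heavy} if its restriction to the rows in $Z_i$ has norm greater than $M^{\beta-\eta\kappa/32}$. Let $Z_{i-1}$ consist of the states which are not good and which index a column of a heavy summand.

Insert the projections $\one_{Z_K},\dots,\one_{Z_0}$ into $T_K\cdots T_1$, from left to right. This produces errors of two kinds.

In an error of the first kind, one factor $\one_{Z_i}T_i$ is restricted to the summands which are not heavy. Such an error is negligible.

An error of the second kind is a sum of $O(1)$ products. Each contains a factor $\one_GT_{i+r}\cdots T_{i+1}$, where $G$ consists of states which are good for $(i,r)$. No projection has yet been inserted inside this factor. Decompose its summands according to $\cC(\varrho-\kappa)$, and those of the other $T_l$ according to $\cC(\varrho)$. The terms containing a negligible part are negligible. The remaining term has row norm $O(N^\varrho M^{-\kappa r})$.

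So if $Z_0$ is empty, then $A$ is of class $\cC(\varrho-2\kappa/K)$. We take $c_*=2\kappa/K$. It remains to show that $Z_0$ is empty when $n$ is large.

\smallskip
\noindent\emph{Step 3: a random trajectory.} Suppose that $Z_0$ contains a state. It fixes the column cells at all times. We choose the row cells one after another, at random.

A state in $Z_{i-1}$ belongs to a heavy summand $A'$ of $T_i$. Let $u$ be a unit left singular vector for the largest singular value of $\one_{Z_i}A'$. Choose the next row with law $|u|^2$. The new state lies in $Z_i$. If $U$ is thin, Lemma \ref{thin} gives
\[
\|\one_Uu\|\le\|\one_UA'\|\,/\,\|\one_{Z_i}A'\|\lesssim M^{-\eta\kappa/32}.
\]
Let $x$ be a point of $X$ in the final cell, and put $c_1=\eta\kappa/20$. For large $n$ the random point $x$ has two properties.
\begin{itemize}
\item[(a)] Given its cell of level $i<K$, the next digit of $x$ in base $M$ lies in any given thin set with probability at most $M^{-c_1}$.
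\item[(b)] Let $r\ge2$ be even, $i>k_0r$ and $i+r\le K$. Given $\bw_{i-k_0r,i+r}$, the integer $\lfloor M^r\sigma_i\rfloor$ has $O(M^{(1-\kappa)r})$ possible values.
\end{itemize}
For (b), note that no state on the trajectory is good, so $\alpha(x)\in\cB(j^*(x))$. The cell $I'$ is not random. The tuple $\bw_{i-k_0r,i+r}$ determines $w^-$, and it determines $j^*(x)$ up to $O(1)$. Finally, $\alpha(x)$ determines $\sigma_i$ up to $O(M^{-r})$.

The next proposition shows that (a) and (b) are incompatible, and this completes the proof. \qed

\section{Spreading of the unstable Jacobian}\label{s8}

\begin{prop}\label{spread}
Assume \eqref{N}. Given $\kappa,c_1\in(0,1)$ and $D_0$, there are $K$ and $D\ge D_0$ such that, for large $n$, no random point satisfies {\rm(a)} and {\rm(b)}.
\end{prop}

\begin{proof}
Apply Proposition \ref{shm} with $\eps_1=c_1\kappa/8$, after increasing $D_0$ to a large constant depending on the dynamics. This gives $D$ and $\eps_2$. Put
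\[
\eps=\min(\eps_2/7,\ c_1\kappa/100).
\]
For an integer $r$ we write $R=rn$, so that $M^r=2^R$.

\smallskip
\noindent\emph{Step 1: a scale at which past and future are almost independent.} By \eqref{Theta},
\begin{equation}\label{det}
\text{if $i-i'\ge k_0r$, then $\bw_{i',j}$ determines $\sigma_j-\sigma_i$ up to $O(2^{-R})$.}
\end{equation}
For $I=[i,j]$ put $\cH_r(I)=H(\lfloor2^R\sigma_j\rfloor\mid\bw_I)$. Then $0\le\cH_r(I)\le R+O(1)$. By \eqref{det}, $\cH_r$ is nonincreasing in $I$, up to $O(1)$, on intervals of length at least $k_0r$.

Let $K-1$ be a power of two. For each power of two $\ell\le K-1$, divide $[1,K]$ into intervals $I$ of length $\ell$. Let $h_\ell$ and $g_{r,\ell}$ be the averages of $H(\bw_I)/(\ell n)$ and $\cH_r(I)/R$ over these intervals. Both lie in $[0,1+o(1)]$. If $I$ has length $2\ell$ and halves $I_\pm$, the average mutual information of $\bw_{I_-}$ and $\bw_{I_+}$ is $2\ell n(h_\ell-h_{2\ell})$. In particular $h_\ell$ is nonincreasing.

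Fix powers of two $\ell_0\ge k_0+1$ and $r_0\ge16/\kappa$. Fix integers $m\ge2/\eps$ and $m'\ge2^{m+1}\ell_0/\eps$, and put
\[
K=\ell_0r_02^{mm'}+1.
\]
For one of the values $r=r_02^{ml}$, $0\le l<m'$, we have $h_{\ell_0r}-h_{2^m\ell_0r}\le2/m'$. For this $r$ and one of the values $\ell=2^l\ell_0r$, $0\le l<m$, we have $g_{r,\ell}-g_{r,2\ell}\le2/m$. Adding the two averaged inequalities, we find $I=[i-\ell,i+\ell]$ such that $\ba=\bw_{I_-}$ and $\bb=\bw_{I_+}$ satisfy
\begin{equation}\label{defect}
H(\ba)+H(\bb)-H(\ba,\bb)+\tfrac12\big(\cH_r(I_-)+\cH_r(I_+)\big)-\cH_r(I)\le2\eps R .
\end{equation}

\smallskip
\noindent\emph{Step 2: a convolution which does not flatten.} Choose a past $y_\ba$ ending with the word of $\ba$, and a future $x_\bb$ starting with the word $w_\bb$ of $\bb$. Write $\ba\sim\bb$ if they meet at a vertex $v$. Put
\begin{gather*}
U=\lfloor2^R\sigma_i\rfloor,\qquad V=\lfloor2^R\sigma_{i+\ell}\rfloor-\lfloor2^R\sigma(y_v,w_\bb)\rfloor,\\
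\theta_{\ba,\bb}=\lfloor2^R\Theta(x_\bb,y_\ba)\rfloor .
\end{gather*}
By \eqref{Theta}, $V=U+\theta_{\ba,\bb}+O(1)$.

Write $\pi$ for the various laws of these variables, and put $f_\ba(u)=\pi(u|\ba)^{1/2}$ and $g_\bb(u')=\pi(u'|\bb)^{1/2}$, the square roots of the conditional laws of $U$ and $V$. These are unit vectors in $\ell^2(\ZZ)$. Property (b) at time $i-r$, together with \eqref{det}, gives
\begin{equation}\label{supp}
\#\operatorname{supp}f_\ba\lesssim2^{(1-\kappa)R}.
\end{equation}

Sum $\pi(\ba)\pi(\bb)f_\ba(u)g_\bb(u')$ over the support of the joint law of $(\ba,\bb,U,V)$. By Jensen's inequality, the base $2$ logarithm of this sum is at least
\[
H(\ba,\bb,U,V)-H(\ba)-H(\bb)-\tfrac12H(U|\ba)-\tfrac12H(V|\bb).
\]
Here $H(U|\ba)=\cH_r(I_-)$, $H(V|\bb)=\cH_r(I_+)$ and $H(U,V|\ba,\bb)\ge\cH_r(I)$. By \eqref{defect}, the sum is at least $2^{-2\eps R}$. On the support we have $u'=u+\theta_{\ba,\bb}+O(1)$. So the Cauchy--Schwarz inequality in $u'$ gives
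\[
\sum_\bb\pi(\bb)\,\Big\|\sum_{\ba\sim\bb}\pi(\ba)f_\ba(\,\cdot-\theta_{\ba,\bb})\Big\|_2\gtrsim2^{-2\eps R}.
\]
Apply the Cauchy--Schwarz inequality in $\bb$ and expand the square. We obtain
\begin{equation}\label{conv}
\sum_{\ba,\ba'}\pi(\ba)\pi(\ba')\,\|f_\ba*\nu_{\ba,\ba'}\|_2\gtrsim2^{-4\eps R},\qquad
\nu_{\ba,\ba'}=\sum_{\bb\sim\ba}\pi(\bb)\,\delta_{\theta_{\ba,\bb}-\theta_{\ba',\bb}},
\end{equation}
where $\ba,\ba'$ end at the same vertex.

Let $r_1=\lfloor\kappa r/8\rfloor\ge\kappa r/16$. For fixed $\ba'$, the event $d(y_\ba,y_{\ba'})\le M^{-r_1}$ leaves $O(1)$ possibilities for $w_{i-r_1,i}$. Given the cell of level $i-r_1$, it therefore leaves $O(1)$ possibilities for the cell of level $i$. A single digit is a thin set, so by (a) this event has probability $O(M^{-c_1r_1})$. This is much smaller than $2^{-5\eps R}$. Hence \eqref{conv} provides a pair with
\[
d_0=d(y_\ba,y_{\ba'})\ge2^{-\kappa R/8},\qquad\|f_\ba*\nu_{\ba,\ba'}\|_2\ge2^{-5\eps R}.
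\]
In particular, the mass of $\nu=\nu_{\ba,\ba'}$ lies between $2^{-5\eps R}$ and $1$.

\smallskip
\noindent\emph{Step 3: the inverse theorem.} Both $f_\ba$ and $\nu$ are supported in intervals of length $O(2^R)$. Normalize them and apply Proposition \ref{shm}, with its parameter $m$ equal to $R+O(1)$. We obtain a set $B$ with
\begin{equation}\label{big}
\nu(B)\ge2^{-(\eps_1+6\eps)R}.
\end{equation}

The set $A$ of that proposition has $\prod_lR_l'$ elements. By \eqref{supp} and $\eps_1\le\kappa/4$, the levels with $R_l'\ge2^{(1-\eps_1)D}$ have total length at most $(1-3\kappa/4)R+O(1)$. At all other levels $R_l''=1$. So there are nonoverlapping intervals $[u,u+D]$, of total length at least $3\kappa R/4-O(1)$, with the following property. The part of $2^{-R}B$ in any interval of length $O(2^{-u})$ is covered by $O(1)$ intervals of length $2^{-u-D}$. In this and the next step, the constants in such covering bounds do not depend on $D$.

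\smallskip
\noindent\emph{Step 4: use of the nonlinearity.} Put $\Psi=\Theta(\cdot,y_\ba)-\Theta(\cdot,y_{\ba'})$, and write $x=w_i\tilde x$. On an event of probability $\nu(B)$, the future $\tilde x$ belongs to the nonrandom set
\[
\Xi=\{\tilde x:\ \Psi(\tilde x)\in2^{-R}B+O(2^{-R})\}.
\]
For each of the intervals $[u,u+D]$ put
\[
u'=\lfloor u+\zeta\log_2u-\log_2(1/d_0)\rfloor .
\]
Discard those with $u\le\log_2(1/d_0)+C$ or $u\ge R-C\log R$. The remaining intervals $[u',u'+D]$ do not overlap, lie in $[0,R]$, and have total length at least $5\kappa R/8-o(R)$.

By the upper bound in \eqref{NT}, $\Psi$ varies by $O(2^{-u})$ on a set of $d$-diameter $O(2^{-u'})$. By the lower bound, two points of such a set whose images are within $O(2^{-u-D})$ are at distance $O(2^{-u'-D})$. So the part of $\Xi$ in such a set is covered by $O(1)$ sets of diameter $O(2^{-u'-D})$.

Now condition on the cell of level $i$, and rescale it to $[0,2^R)$. There are $O(1)$ possible words $w_i$. For each of them, the map from $\tilde x$ to the position of $x$ multiplies distances by a factor $\asymp2^R$. As $D$ is large, the positions compatible with $\tilde x\in\Xi$ form a set which is flat on all the intervals $[u',u'+D]$.

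Discard the at most $r$ intervals which have a multiple of $n$ in their interior. The total length that remains is at least $\kappa R/2$. So at least $3\kappa r/8$ of the $r$ ranges $[ln,(l+1)n]$ contain flat intervals of total length at least $\kappa n/8$. For each such range, given the earlier digits, the event $\tilde x\in\Xi$ confines the next digit to a thin set. By (a),
\[
\nu(B)\le M^{-3c_1\kappa r/8}=2^{-3c_1\kappa R/8}.
\]
This contradicts \eqref{big}, because $\eps_1+6\eps<c_1\kappa/4$.
\end{proof}

\appendix
\section{The nonlinearity condition for discs}

We prove \eqref{N}, with $\zeta=1$, for the discs of Theorem \ref{t1}. We may take $a=1$.

\subsection*{The equations of motion}

Let $\theta_k$ be the direction of the $k$th flight. Let $p_k\in[-1,1]$ be its impact parameter relative to the disc that it hits. If this flight joins discs whose centres differ by $R_ke^{i\theta_k^0}$, then
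\[
\theta_{k+1}=\theta_k+\pi+2\arcsin p_k,\qquad p_k=p_{k-1}-R_k\sin(\theta_k-\theta_k^0).
\]
List these variables in their natural order as $(z_j)$. After suitable changes of sign the equations become
\[
z_{j-1}+z_{j+1}=V_j'(z_j).
\]
With $s=\sqrt{1-p^2}$, the derivatives of $V_j$ are as follows:
\[
\begin{array}{llll}
\text{flight:}&V''=L\ge\sqrt{32},\quad&|V'''|\le2,&V''''=-L,\\[2pt]
\text{reflection:}\quad&V''=2/s,&|V'''|=2|p|/s^3,\quad&V''''=(2+4p^2)/s^5.
\end{array}
\]
Here $L=R_k\cos(\theta_k-\theta_k^0)$, and we used $R_k\ge6$ and $|p_k-p_{k-1}|\le2$.

Fix a finite itinerary with sites $0,\dots,n+1$, the first and last being reflections. Let $H$ be the $n\times n$ tridiagonal matrix with diagonal entries $V_j''$ and off-diagonal entries $-1$. Define its Schur complements by
\[
\varsigma_j^\pm=V_j''-1/\varsigma_{j\pm1}^\pm,\qquad\varsigma_1^-=V_1'',\quad\varsigma_n^+=V_n''.
\]
By induction, $\varsigma_j^\pm\ge5$ at flights and $\varsigma_j^\pm\ge1.8/s$ at reflections. So $H$ is positive definite.

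The no-eclipse condition keeps $s$ bounded below at the interior reflections. By continuation from a trapped orbit, the interior $z_j$ are smooth functions of $(z_0,z_{n+1})\in[-1,1]^2$. Put $G=H^{-1}$ and $g_j=G_{jj}$. Then
\[
\frac{\partial z_j}{\partial z_0}=G_{j1},\qquad\frac{\partial z_j}{\partial z_{n+1}}=G_{jn},\qquad b:=G_{1n}=\frac1{\det H},
\]
and $G_{jn}G_{k1}=b\,G_{jk}$ for $j\le k$. The entries of $G$ decay exponentially away from the diagonal. So the first derivatives of $\log b$ are bounded uniformly in $n$.

\subsection*{Rectangles}

The corners of a small rectangle $Q$ share a long maximal finite itinerary, to which we apply the above. We have $|Q|\asymp b$ and $\log(1/|Q|)\asymp n$. Changing the future moves $z_0$ by $O(b)$ and $z_{n+1}$ by $\asymp1$. Changing the past moves $z_{n+1}$ by $O(b)$ and $z_0$ by $\asymp1$.

We compute $\Delta(Q)$ using the expansion factors $dz_{j+1}/dz_j$ along unstable leaves. The sum of their logarithms over $j<0$ changes by $O(b)$ when the future is changed. The sum over $j>n$ changes by $O(b)$ when the past is changed.

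The product of the remaining factors is $(\varsigma-G_{11})/b$, where $\varsigma=dz_1/dz_0$ along the unstable leaf. The quantity $\varsigma-G_{11}$ is bounded below. It changes by $O(b)$ when the future is changed, because $\partial G_{11}/\partial z_{n+1}=\partial b/\partial z_0=O(b)$. Therefore
\[
\Delta(Q)=\pm\iint b\,\mathcal K\,dz_0\,dz_{n+1}+O(b),\qquad
\mathcal K=\frac1b\,\frac{\partial^2\log\det H}{\partial z_0\,\partial z_{n+1}},
\]
where the integral is over a box with sides $\asymp1$. It is enough to prove that $\mathcal K\asymp n$ for large $n$, uniformly on $[-1,1]^2$.

\subsection*{The sign of $\mathcal K$}

Put $t_j=V_j'''g_j^{3/2}$ and $c_{jk}=G_{jk}/\sqrt{g_jg_k}$. Differentiating the equations of motion twice gives
\[
\frac{\partial^2z_j}{\partial z_0\,\partial z_{n+1}}=-b\sum_kG_{jk}V_k'''g_k .
\]
Combining this with $\partial\partial'\log\det H=\operatorname{tr}(G\,\partial\partial'H)-\operatorname{tr}(G\,\partial H\,G\,\partial'H)$, we get
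\begin{equation}\label{K}
\mathcal K=\sum_j\big(V_j''''g_j^2-2t_j^2\big)-\sum_{j\ne k}t_jt_k\,\frac{3c_{jk}+c_{jk}^3}2 .
\end{equation}
Clearly $\mathcal K=O(n)$. For the lower bound we use $g_j^{-1}=V_j''-1/\varsigma_{j-1}^--1/\varsigma_{j+1}^+$.

At a flight, $g_j\le(L-10/9)^{-1}\le0.22$. Hence
\[
Lg_j^2\le0.274,\qquad t_j^2\le0.0426,\qquad|t_j|\le0.207 .
\]
At a reflection, $g_j=\varkappa s/2$ with $1\le\varkappa\le1+s/4$. With $T=|p|/s$, so that $s^{-3}\ge1+3T^2/2$, we have
\[
V_j''''g_j^2-2t_j^2=\frac{\varkappa^2}{s^3}\Big(\frac12-(\varkappa-1)p^2\Big)\ge\frac{\varkappa^2}2(1+T^2).
\]

For $j<k$, $c_{jk}$ is the product of the numbers $c_{l,l+1}$ over $j\le l<k$. Also $c_{l,l+1}^2=1/(\varsigma_l^-\varsigma_{l+1}^+)\le s/9$, where $s$ belongs to whichever of the two sites is a reflection. Put $\tilde t_j=|t_j|$ at flights, and $\tilde t_j=\sqrt s\,|t_j|=\varkappa^{3/2}T/\sqrt2$ at reflections. The last sum in \eqref{K} is at most
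\[
\frac{14}9\sum_{j\ne k}3^{-|j-k|}\,\tilde t_j\tilde t_k\le\frac7{18}\sum_j\tilde t_j^{\,2}+\frac73\cdot0.207\sum_{\text{reflections}}\tilde t_j ,
\]
where we separated even and odd values of $j-k$.

So each reflection contributes to $\mathcal K$ at least
\[
\varkappa^2\Big(\frac12+\frac{T^2}4-0.342\,T\Big)\ge0.383 ,
\]
and each flight contributes at least
\[
-0.274-\Big(2+\frac7{18}\Big)\cdot0.0426\ge-0.376 .
\]
Flights and reflections alternate. Hence $\mathcal K\ge0.003\,n-1$, which proves \eqref{N}. \qed

\end{document}
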